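\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title{Hyperuniformity of activated random walk on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Particles are added one at a time to an interval of $N$ sites, where they perform activated random walk and are lost at the two ends. The stationary state of this chain is expected to be hyperuniform, meaning that its particle counts fluctuate on a smaller order than those of independent particles. We prove this for every sleep rate. The total count has variance $O(N^{1-\epsilon})$, and the count in a typical window of length $m$ has variance $O(m^{1-\epsilon})$. This gives the one-dimensional case of a conjecture of Levine and Silvestri.
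\end{abstract}

\section{Introduction}

Activated random walk (ARW) is a frog model in which the frogs can go back to sleep. Active particles perform independent simple symmetric random walks at rate $1$. A particle that is alone on its site falls asleep at rate $\lambda\in(0,\infty)$, and it wakes when another particle arrives. On $\ZZ$ there is a critical density $\rho_c$ below which activity dies out locally and above which it does not (see \cite{Rolla}). In the driven version, particles live on $\{1,\dots,N\}$ and are removed when they leave, and a new particle is added whenever all are asleep. The sleeping configurations form a Markov chain on $\{0,1\}^N$, whose stationary distribution we call $\pi_N$.

A basic question is how evenly $\pi_N$ spreads its particles. Simulations and non-rigorous theory say that the critical states of stochastic sandpiles are hyperuniform, with a variance of roughly $m^{1/2}$ for a window of length $m$ in one dimension \cite{HL,GDM,Wiese}. Levine and Silvestri \cite{LS} conjectured that for the infinite-volume stationary state of ARW on $\ZZ^d$, the count in a cube of side $m$ has variance $O(m^\alpha)$ for some $\alpha<d$.

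The rigorous results on the line are laws of large numbers and large deviation bounds. Hoffman, Johnson and Junge \cite{HJJ2} proved that the density of $\pi_N$ tends to $\rho_c$, with exponential concentration, by encoding odometers as paths in a process they call layer percolation. Forien \cite{Forien} gave a second proof of the convergence. The work closest to ours is that of Johnson, Junge and Meisel \cite{JJM}. They show that subintervals of length down to order $\log N$ have density near $\rho_c$, and they conjecture that one exponent governs density fluctuations, avalanches and remixing. As far as we know, no bound of the form $o(N)$ on the variance has appeared.

Our strategy loosely resembles the recurrence proofs for the frog model on trees by Hoffman, Johnson and Junge \cite{HJJ1} and Rosenberg \cite{Ros}. Those proofs first find a self-similar process, in which the part of the system that has just been entered is a fresh copy of the whole. Monotonicity then allows the unknown law to be replaced by a one-parameter exponential bound. Finally, one step of the recursion is shown to improve the parameter; in \cite{Ros} this is done beyond a threshold, and the finite initial range is treated separately. For ARW the recursion does not close on a generating function. We will instead run it on a single exponential moment.

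\medskip
\noindent
{\bf The main result and an outline of its proof.} Let $\zeta$ have law $\pi_N$, and write $\zeta(a,b]$ for the number of particles on the sites $a+1,\dots,b$.

\begin{theorem}\label{main}
For every $\lambda\in(0,\infty)$ there are $\epsilon>0$ and $C<\infty$ such that
\begin{itemize}
\item[(i)] $\EE\big(\zeta(0,N]-\rho_cN\big)^2\le CN^{1-\epsilon}$ for all $N\geq1$;
\item[(ii)] $\displaystyle\limsup_{N\to\infty}\frac1N\sum_{a=0}^{N-m}\EE\big(\zeta(a,a+m]-\rho_cm\big)^2\le Cm^{1-\epsilon}$ for all $m\geq1$.
\end{itemize}
\end{theorem}

By (ii), every weak limit point of $\pi_N$ seen from a uniformly chosen site has window variances $O(m^{1-\epsilon})$. The conjecture in \cite{LS} is stated for a limit $\pi$ that is assumed to exist and to be the same along every exhaustion of $\ZZ$. Such a $\pi$ is also the limit seen from a uniform site, so Theorem \ref{main} gives the conjectured bound for $d=1$. We do not prove that $\pi$ exists, and our $\epsilon$ is far smaller than the predicted value.

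In Section 2.1 odometers are replaced by paths whose slope records the excess of sleeping particles. In Section 2.2 we define a number $w_m$ that measures the fluctuations of these paths over $m$ sites. Section 2.3 shows that $w_{Kn}$ is at most about $\sqrt K\,w_n$, and that it is much smaller if the location of the best path cannot be predicted from its past. Sections 2.4 and 2.5 prove this unpredictability: at each of many scales, a competing path has a fixed chance of taking the lead. Section 2.6 returns to ARW.

Several tools are borrowed. The paths are a variant of the layer percolation of \cite{HJJ2}. The martingale and the control of its mean adapt arguments of Kesten \cite{Kesten} and Alexander \cite{Alex} for first passage percolation. The link between small variance and delocalized optimal paths is familiar from \cite{BKS,Chat}, and multi-scale improvement of fluctuation bounds is the approach of Basu, Sidoravicius and Sly \cite{BSS}. The inequality used in \cite{BKS} is not effective here, because changing one instruction can set off a large avalanche.

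\section{Hyperuniformity for $\pi_N$}

The constants $c,C>0$ depend only on $\lambda$ and may change from line to line. We omit integer parts when the rounding is absorbed by the constants. We often use the fact that $x\le y+|x|/2$ and $y\ge0$ imply $x\le2y$. For a random variable $X$, let $\|X\|_*=\inf\{a>0:\EE e^{|X|/a}\le2\}$.

\medskip
\noindent
2.1. {\bf Paths and their self-similarity.} To each $(x,j)\in\ZZ^2$ attach an independent \emph{atom} $\xi_x(j)$. It consists of an integer $g_x(j)$, equal to $i\ge0$ with probability $2^{-i-1}$, and independent Bernoulli$(\frac{\lambda}{1+\lambda})$ variables $\sigma_x(j,i)$ for $0\le i\le g_x(j)$. Define $\Lambda_x$ on $\ZZ$ by $\Lambda_x(0)=0$ and $\Lambda_x(j+1)=\Lambda_x(j)+g_x(j)$.

A \emph{state} is a pair $z=(p,v)\in\ZZ^2$, with \emph{position} $p$ and \emph{slope} $v$. We think of $x$ as time. Given $\eta:\ZZ\to\ZZ$, a \emph{path} across $I=[s,t]$ is a sequence of states $(p_x,v_x)_{s\le x\le t}$ such that for each $x\in(s,t]$ there is an $i\in\{0,\dots,g_x(p_{x-1})\}$ with
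\begin{equation}\label{step}
v_x\le p_x-R_x\le v_{x-1}+\sigma_x(p_{x-1},i)-\eta(x),\qquad\text{where }R_x=\Lambda_x(p_{x-1})+i.
\end{equation}
In ARW, $\eta(x)$ will be the initial number of particles at $x$, $p_x$ the number of jumps from $x+1$ to $x$, and $R_x$ the number from $x$ to $x+1$.

Write $z\to z'$ if some path joins $z$ to $z'$. This relation is preserved when the slope of $z$ is raised or that of $z'$ is lowered. The \emph{gain} of a path is its final slope minus its initial slope, and $T_I(z)$ is the largest gain of a path from $z$ across $I$.

\begin{lemma}\label{shift}
Fix a state $(\Gamma_s,\nu_s)$ and a sequence $\tilde\eta$. For $x>s$ put
$$\nu_x=\nu_{x-1}+\tilde\eta(x)-\eta(x),\qquad \Gamma_x=\Lambda_x(\Gamma_{x-1})+\nu_x,\qquad\tilde\xi_x(j)=\xi_x(\Gamma_{x-1}+j).$$
Then $\tilde\xi$ has the same law as $(\xi_x)_{x>s}$. Moreover $(p_x,v_x)$ is a path for $(\xi,\eta)$ if and only if $(p_x-\Gamma_x,v_x-\nu_x)$ is a path for $(\tilde\xi,\tilde\eta)$.
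\end{lemma}

\begin{proof}
The shift $\Gamma_{x-1}$ is determined by the atoms before time $x$. The substitution subtracts $\nu_x$ from all three members of \eqref{step}.
\end{proof}

We call this \emph{recentering}. When $\tilde\eta=\eta$, we call $\Gamma$ the \emph{reference curve} of the given state. The lemma shows that the field $(T_I(z))_{z\in\ZZ^2}$ is stationary. It also shows that $T_I(z)+\eta(I)$, where $\eta(I)=\sum_{s<x\le t}\eta(x)$, has the law of $T^0_{|I|}$, the largest gain in $|I|=t-s$ steps when $\eta=0$. We have $0\le T_m^0\le m$, and following one optimal path by another shows that $\EE T^0_m$ is superadditive. Hence we can define
$$\rho=\lim_{m\to\infty} \EE T^0_m/m=\sup_m\EE T^0_m/m\in[0,1].$$
Call $\eta$ \emph{balanced} on $I$ if it takes values in $\{0,1\}$ and $|\eta(J)-\rho|J||\le1$ for all subintervals $J$. An example is $\eta(x)=\lfloor\rho x\rfloor-\lfloor\rho(x-1)\rfloor$. A \emph{scale} is a power of two, and a \emph{block} is an interval whose length is a scale and on which $\eta$ is balanced.

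The monotonicity we need is the following.

\begin{lemma}\label{switch}
Suppose $z\to z'$ and $\tilde z\to\tilde z'$ across $I$, with $p<\tilde p$ and $p'\ge\tilde p'$. Then $z\to\tilde z'$.
\end{lemma}

\begin{proof}
Let $x$ be the first time with $p_x\ge\tilde p_x$. Since $p_{x-1}<\tilde p_{x-1}$, we have $R_x\le\tilde R_x$, and so $\tilde v_x\le\tilde p_x-R_x\le p_x-R_x$. Thus \eqref{step} allows a step from $z_{x-1}$ to $\tilde z_x$.
\end{proof}

\medskip
\noindent
2.2. {\bf The fluctuation scale $w_m$.} If there were no fluctuations, paths for a balanced $\eta$ would just be concave functions. We now measure the error in this picture.

A \emph{chord} on $I=[s,t]$ is an affine function $\gamma$ with integer values at $s$ and $t$. Its slope is $\gamma'$, and the chord of a path joins its two end positions. A \emph{line} is an affine function with integer coefficients. The line through a state at a given time has that position and slope. For an affine function, put $\|\gamma\|_I=|\gamma'|+\max_I|\gamma|/|I|$.

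\begin{defn}
The defect $e_I(\gamma)$ is the least integer $e\ge1$ with the following properties.
\begin{itemize}
\item[(D1)] Every path with chord $\gamma$, initial slope $v$ and final slope $v'$ has $v'-e\le\gamma'\le v+e$.
\item[(D2)] Every such path has $|p_x-\gamma(x)|\le|I|\,\big(e+2(v-v')_+\big)$ for all $x\in I$.
\item[(D3)] $(\gamma(s),v)\to(\gamma(t),v')$ whenever $v\ge\gamma'+e$ and $v'\le\gamma'-e$.
\end{itemize}
For a line $\ell$ and $H\ge100$, let
$$Y_I^H(\ell)=\sup_\gamma\big\{e_I(\gamma)-\|\gamma-\ell\|_I/H\big\}\ \ge1 .$$
We drop $H$ when $H=100$ and $\ell$ when $\ell=0$. Finally, $w_m$ is the largest value of $\|Y_I\|_*$ over blocks of length $m$.
\end{defn}

Most of the paper is devoted to the next theorem, which is proved in Section 2.5.

\begin{theorem}\label{power}
There are $\chi\in(0.49,0.5)$ and $A<\infty$ such that $w_m\le Am^\chi$ for every scale $m$.
\end{theorem}

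We begin with three general lemmas.

\begin{lemma}\label{cover}
Let $I$ be a block of length $m$ and let $w\ge\max(w_m,H,\|\ell\|_I^{1/2})$. Then $\PP(Y_I^H(\ell)>y)\le CH^2e^{-cy/w}$. In particular $\|Y^H_I(\ell)\|_*\le Cw\log H$.
\end{lemma}

\begin{proof}
Let $\ell_1$ be any line, and let $\Gamma$ be the reference curve that starts with its position and slope. Then $\Gamma-\ell_1$ is a martingale whose increment is, up to sign, a sum of $|\Gamma_{x-1}|$ centered geometric variables. Until $|\Gamma-\ell_1|$ exceeds $mr$, the increments have Laplace transform at most $\exp(C\theta^2m(\|\ell_1\|_I+r))$ for $|\theta|\le\frac14$. Therefore
\begin{equation}\label{noise}
\PP\big(\max\nolimits_I|\Gamma-\ell_1|>mr\big)\le2\exp\Big(-\frac{cr^2}{\|\ell_1\|_I+r}\Big).
\end{equation}
Outside this event, recentering gives $Y_I(\ell_1)\le\tilde Y_I+3r+1$, where $\tilde Y_I$ has the law of $Y_I$.

We may assume $y\ge w$. For $r=y,2y,4y,\dots$, choose $CH^2$ lines $\ell_1$ so that each chord within distance $Hr$ of $\ell$ is within distance $r$ of one of them. Each of these lines has $\PP(Y_I(\ell_1)>r/4)\le Ce^{-cr/w}$. If none of these events occurs, then $e_I(\gamma)\le r/2$ whenever $\|\gamma-\ell\|_I\le Hr$. This implies $Y_I^H(\ell)\le y$.
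\end{proof}

Suppose $I$ is cut into intervals $I_1,\dots,I_k$ with $\mu_i=|I_i|/|I|\le\frac12$. A path across $I$ then has chords $\gamma_i$ on the pieces, with defects $e_i$, and slopes $v_0,\dots,v_k$ at their endpoints. Its \emph{slope sequence} is $v_0,\gamma_1',v_1,\dots,\gamma_k',v_k$. Its \emph{rise} is the largest amount by which a term of this sequence exceeds an earlier term. By (D1), the rise is at most $2\sum e_i$.

\begin{lemma}\label{concat}
(a) Let a path have chord $\gamma$, and put $d=\sum\mu_i|\gamma_i'-\gamma'|$. If $h\ge0$, and the rise and every $e_i$ are at most $h+d/10$, then the path satisfies (D1) and (D2) with $e=5h$.

(b) $Y_I^H(\ell)\le C\sum_iY_{I_i}^{H_i}(\ell)$, where $H_i=100H/\mu_i^2$.
\end{lemma}

\begin{proof}
(a) Some $\gamma_i'$ is at least $\gamma'+d/2$, and some is at most $\gamma'-d/2$. So $v_0-\gamma'$ and $\gamma'-v_k$ are both at least $0.4d-h$, which gives (D1). Put $a=v_0-v_k+2h$. Then $d\le1.25a$ and $v_{i-1}-v_i\le a+d/5\le1.25a$. The chords $\gamma_i$ are within $|I|d/2$ of $\gamma$. By (D2) on the pieces, the path is within distance
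$$|I|\big(\tfrac d2+\tfrac12(h+\tfrac d{10}+2.5a)\big)\le|I|(2a+h)$$
of $\gamma$, which gives (D2).

(b) Write $y_i=Y_{I_i}^{H_i}(\ell)$, $y=\sum y_i$, $\delta=1/(100H)$ and $r=\|\gamma-\ell\|_I$. For any polygon $(\gamma_i)$ with the same ends as $\gamma$,
$$e_i\le y_i+\delta\mu_i\big(r+|\gamma_i'-\gamma'|+d\big).$$
So (a) applies to every path with chord $\gamma$, with $h=2y+2\delta r$. For (D3), put $E_i=4y_i+\mu_i(y+2\delta r)$ and $E=\sum E_i$. Take the polygon with $\gamma_i'-\gamma_{i+1}'=E_i+E_{i+1}$ and round its corners to integers. Its slopes are within $2E+1$ of $\gamma'$, so $e_i\le E_i-3$. The paths supplied by (D3) on the pieces can therefore be joined. This proves (D3) on $I$ with $e=3E=15y+6\delta r$.
\end{proof}

For a single step, \eqref{step} bounds the defect of a chord starting at $p$ by $|\Lambda_x(p)-p|+|\Lambda_x(p+1)-p|+1$. Chernoff's bound and the last two lemmas now give
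\begin{equation}\label{double}
1\le w_1<\infty,\qquad w_{2m}\le Cw_m.
\end{equation}

\begin{lemma}\label{overtake}
Let $|I|=m$ and $D\ge0$. Every state reachable across $I$ from $(p,v)$ is reachable from $(p-D,v+2D/m+Ce)$, where $e=Y_I^H+(|v|+|p|/m)/H$.
\end{lemma}

\begin{proof}
We may assume $D\geq1$. By (D1), paths from $(p,v)$ end at positions at most $p+m(v+4e)$. The chord from $p-D$ to this position has defect at most $Ce+D/m$. Apply (D3) to it, and then Lemma \ref{switch}.
\end{proof}

\medskip
\noindent
2.3. {\bf Passing from scale $n$ to scale $Kn$.} In this section $K$ is a sufficiently large power of two and $L=\log K$. The interval $I$ consists of $K$ blocks $I_k$ of length $n$, and $w\ge\max(w_n,K^{10})$. A \emph{run} is a union of consecutive blocks. Put
$$Y_k=Y_{I_k}^{K^{10}},\qquad S=\sum_kY_k,\qquad Z=K^{1.1}w,\qquad\|(p,v)\|=|v|+|p|/n.$$
The $Y_k$ are independent, and Lemmas \ref{cover} and \ref{concat} give
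\begin{equation}\label{tails}
\PP(Y_k>y)\le K^Ce^{-cy/w},\qquad\PP(S>y)\le K^{CK}e^{-cy/w},\qquad Y_I^{K^7}\le CS.
\end{equation}
In particular $\|S\,1_{\{S>cZ\}}\|_*\le Cw$.

Consider a path across a run $J$ from $z=(p,v)$ to a final slope $v'$. Let $R$ be the largest absolute value in its slope sequence. Its rise is at most $2S+2K^{-9}(|p|/n+(K+1)R)$. It follows that
\begin{equation}\label{conf}
R\le C\big(S+|v|+|v'|+K^{-9}|p|/n\big),\qquad|T_J(z)|\le C\big(S+K^{-8}\|z\|\big),
\end{equation}
where the lower bound on $T_J(z)$ comes from using (D3) in each block.

The first lemma says that the gain cannot be very negative with overwhelming probability.

\begin{lemma}\label{mean}
If $J$ is a run and $1/K\le\theta w\le c$, then $\EE e^{2\theta T_J(z)}\ge K^{-C}$.
\end{lemma}

\begin{proof}
Let $Q=\{(p,0):0\le p<nw\}$. Let $\mathcal A$ be the set of pairs $(\lfloor p'/nw\rfloor,\lceil v'/w\rceil)$ over states $(p',v')$ reachable from $Q$ across $J$, and put $\Theta=\EE\sum_{(i,j)\in\mathcal A}e^{\theta jw}$. Once its slope is rounded up, each reachable state lies in a translate $Q+(inw,jw)$ with $(i,j)\in\mathcal A$.

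Place $r$ copies of $J$ in a row, with the same values of $\eta$ and independent atoms. Recentering at each translate shows that the largest gain $T^{(r)}$ across all the copies has $\EE e^{\theta T^{(r)}}\le\Theta^r$. The definition of $\rho$ gives $\EE T^{(r)}\ge-rK-o(r)$. So Jensen's inequality gives $\Theta\ge e^{-\theta K}\ge\frac12$.

Let $T^*$ be the largest gain from $Q$. By \eqref{conf}, at most $CK(1+|j|+S/w)$ elements of $\mathcal A$ have second coordinate $j$, and $|T^*|\le C(S+w)$. Hence $\Theta\le CK^3\,\EE[(1+S/w)e^{\theta T^*}]$. Let $I_k$ be the first block of $J$. On the event $\lceil Y_k/w\rceil=a$, Lemma \ref{overtake} gives $T^*\le Caw+T_J(0,Caw)$. By Cauchy--Schwarz, \eqref{tails} and stationarity,
$$\tfrac12\le K^C\sum_{a\ge1}e^{(C\theta w-c)a}\big(\EE e^{2\theta T_J(z)}\big)^{1/2}.$$
The series converges when $\theta w$ is small.
\end{proof}

The second lemma recovers $Y_I$ from polynomially many gains. A \emph{grid state} is one of the form $(inw,jw)$ with $|i|,|j|\le K^8$.

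\begin{lemma}\label{grid}
Suppose $S\le Z$ and $E\ge w+\max_kY_k$. Suppose that for every run $J$ and every grid state there is a state $z^+$ within distance $w$ of it with $T_J(z^+)\le E$. Then $T_J(z)\le CE$ for all runs $J$ and all $\|z\|\le K^7w$. If there are likewise states $z^-$ with $T_J(z^-)\ge-E$, then $Y_I\le CLE$.
\end{lemma}

\begin{proof}
By \eqref{tails} and \eqref{conf} we may assume $E\le Z$. Let $\|z\|\le K^7w$. Choose $z^+$ at most $4nw$ to the left of $z$, with slope larger by about $CE$. Lemma \ref{overtake} gives $T_J(z)\le CE$. Choosing $z^-$ to the right, with smaller slope, gives $T_J(z)\ge-CE$ in the same way.

By \eqref{tails}, chords with $\|\gamma\|_I>K^2w$ have defect below $\|\gamma\|_I/100$. So let $\|\gamma\|_I\le K^2w$, and take a path with chord $\gamma$. If $d\ge K^2w$, then $2\sum e_i\le d/10$. If $d<K^2w$, then its block chords and its states at interior block ends have norm at most $K^6w$. In that case $e_i\le E$, and the bound on gains shows that the rise is at most $CE$. In both cases Lemma \ref{concat}(a) gives (D1) and (D2) with $e=CE$.

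For (D3), consider an optimal path across a run from a state $(p,v)$ of norm at most $K^5w$. By \eqref{conf}, the bound on gains applies at all its block ends. So its whole slope sequence is within $C'E$ of $v$, for some constant $C'$. We use such paths to steer toward the end of $\gamma$.

Let $a$ be the slope of the chord from the current position to the target, and suppose the current slope is at least $a+2C'E$. Lower it to that value, and follow an optimal path for half of the remaining time. The new chord slope $a_1$ lies in $[a-3C'E,a-C'E]$. The new slope is at least $a+C'E\ge a_1+2C'E$, so the step can be repeated. After $\log_2K$ steps one block remains, and (D3) for that block brings us exactly to the target. The final slope is at least $\gamma'-CLE$.
\end{proof}

Now fix a run $J$, number its blocks from $1$, and let $T=T_J(0,0)$. Let $\FF_k$ be generated by the atoms of the first $k$ blocks. We use two profiles at the end of block $k$. Let $\varphi_k(p)$ be the largest slope with which position $p$ can be reached from $(0,0)$, or $-\infty$ if there is none. Let $\beta_k(p)$ be the least $v$ such that $(p,v)$ can reach a nonnegative slope at the end of $J$.

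By Lemma \ref{shift}, $\beta_k$ is stationary in $p$. The same lemma shows that a fixed set of states is as likely to reach slope $i$ as that set, lowered by $i$, is to reach slope $0$. So if $\cl$ denotes truncation to $[-Z,Z]$, then
\begin{equation}\label{pair}
\EE[\cl T\mid\FF_k]=F_k(\varphi_k),\qquad\text{where }F_k(\varphi)=\EE\cl\Big(\max_p\big(\varphi(p)-\beta_k(p)\big)\Big).
\end{equation}
Let $p^*$ be the leftmost maximizer of $\varphi_k-\beta_k$. By \eqref{conf}, we have $\varphi_k\le CS$ and $|\beta_k(p)|\le C(S+K^{-8}|p|/n)$, and reachable positions satisfy $|p|\le CKn(S+|\varphi_k(p)|)$. Hence, whenever the maximum is at least $-Z$,
\begin{equation}\label{loc}
|\varphi_k(p^*)|,\ \ |\beta_k(p^*)|,\ \ |p^*|/(Kn)\ \le\ C(S+Z).
\end{equation}
The same bound then holds for the slope sequence of any path from $(0,0)$ to $(p^*,\varphi_k(p^*))$.

Let $\Delta_k$ be the $k$th increment of the martingale \eqref{pair}, multiplied by the indicator that $Y_i\le Z$ for all $i<k$. Put $s_k=\EE[\Delta_k^2\mid\FF_{k-1}]^{1/2}$.

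\begin{prop}\label{diffusive}
(a) $\|Y_I\|_*\le L^C\sqrt K\,w$.

(b) Let $1\le G\le K^{0.01}$. If $\PP(\sum_ks_k>Kw/G)\le\exp(-K^{0.02})$ for every run, then $\|Y_I\|_*\le L^C\sqrt{K/G}\,w$.
\end{prop}

\begin{proof}
Suppose $Y_i\le Z$ for $i<k$. Take two realizations of block $k$, giving $(\varphi_k,Y_k)$ and $(\tilde\varphi_k,\tilde Y_k)$, and put $y=Y_k+\tilde Y_k+w$. We claim that $F_k(\varphi_k)-F_k(\tilde\varphi_k)\le Cy$.

This is trivial if $y>Z$. The event that a later block has $Y_i>Z$ contributes at most $w$. On its complement, suppose the maximum in \eqref{pair} is at least $-Z$. By \eqref{loc}, the last chord of the path to $p^*$ has defect at most $y$. So does the chord in the second realization that has the same start and ends $2ny$ further left. Using (D1) for the first chord and (D3) for the second gives
\begin{equation}\label{replace}
\tilde\varphi_k(p^*-2ny)\ge\varphi_k(p^*)-5y.
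\end{equation}
The claim follows, because $\beta_k$ is stationary.

Thus $|\Delta_k|\le C(Y_k+Lw)$ and $s_k\le CLw$. Taylor's formula and Cauchy--Schwarz give
$$\EE[e^{\theta\Delta_k}\mid\FF_{k-1}]\le\exp(C\theta^2Lw\,s_k)\qquad\text{for }|\theta|\le c/(Lw).$$
Take $G=1$ in case (a). Put $a=L\sqrt{K/G}\,w$ and $X=\sum\Delta_k$. We always have $\EE e^{\pm2X/a}\le e^{CG}$. In case (b), the event $\sum s_k\le Kw/G$ contributes at most $C$ to $\EE e^{\pm X/a}$. By Cauchy--Schwarz, its complement contributes at most $\exp(CG-K^{0.02}/2)$. In both cases $\|X\|_*\le Ca$.

Let $\mu=\EE\cl T$. Then $T-\mu=X$ if $S\le cZ$, and $|T-\mu|\le CS$ otherwise. So $\|T-\mu\|_*\le Ca$. Since $\EE T\le K$, we get $\mu\le Ca$. Lemma \ref{mean} with $\theta=c/a$ gives $\mu\ge-CLa$. Hence $\|T_J(z)\|_*\le CLa$ for all $J$ and $z$.

Let $E$ be $w+\max_kY_k$ plus the largest $|T_J(z)|$ over runs and grid states. Then $\|E\|_*\le CL^2a$. Lemma \ref{grid} and \eqref{tails} give $Y_I\le CLE+CS\,1_{\{S>Z\}}$, which finishes the proof.
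\end{proof}

Part (a) and \eqref{double} show that for all powers of two $k$,
\begin{equation}\label{apriori}
w_{km}\le Ck^{0.6}w_m\qquad\text{whenever }w_m\ge k^{10}.
\end{equation}

\medskip
\noindent
2.4. {\bf Large gains at regular scales.} Let $u_m$ be the maximum of $(m/r)^{0.4}w_r$ over scales $r\le m$. Call $m$ \emph{regular} if $u_m=w_m$. We show that at a regular scale, fluctuations of order $w_m$ occur in the upward direction.

\begin{prop}\label{burst}
There is a $c_0>0$ with the following property. Let $m$ be regular, and let $W=w_m$ and the power of two $j$ be at least $1/c_0$. Then $\PP(T_I(z)\ge c_0jW)\ge c_0^{\,j}$ for every block $I$ of length $jm$.
\end{prop}

\begin{proof}
We choose a large power of two $K_1$, then a much larger power of two $k$, and we take $W$ large in terms of both. By \eqref{double}, $m$ is then large too. Put $b=k^{-0.3}W$. It suffices to find a multiple $r\le km$ of $m/k$ with
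\begin{equation}\label{seed}
\PP(T^0_r>\rho r+b)>e^{-k^3}.
\end{equation}
Indeed, we can then join $\lfloor jm/r\rfloor$ independent stretches of this kind. At most $k^2$ blocks of length $m/k$ remain, and each costs at most $CW$ with probability at least $\frac12$. So suppose that \eqref{seed} fails for all such $r$, and let $I$ be any block of length $m$. We will show that $\|Y_I\|_*\le W/2$, contradicting the definition of $W$.

\smallskip
\emph{Step 1: nearly straight paths are likely.} Let $q$ be a power of two of order $(\log k)^2$. Place $q$ independent copies of $I$ in a row. Apply Section 2.3 with $n=m/k$, $K=qk$ and $w=k^{-0.4}W$, which regularity permits. Every gain over a run exceeds $2b$ with probability at most $e^{-k^3}$.

Let $T$ be the largest gain from $(0,0)$ across all the copies. Lemma \ref{mean} gives $\EE e^{T/b}\ge K^{-C}$. Since $T\le CS$ and $b=k^{0.1}w$, we have $\EE e^{2T/b}\le2^K$. By Cauchy--Schwarz the event $T>2b$ contributes negligibly to $\EE e^{T/b}$, and therefore
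$$\PP(T\ge-CLb)\ge K^{-C}.$$
Outside an event of probability at most $K^Ce^{-ck^{0.1}}$, all $Y_i$ are at most $b$ and all gains from grid states are at most $2b$. If also $T\ge-CLb$, then \eqref{conf} and Lemma \ref{grid} show that the slope sequence of an optimal path is bounded by $CLb$.

Put $\delta=k^{-1/4}$. Call a path \emph{flat} if $|v_x|\le\delta W$ and $|p_x|\le\delta mW$ at the ends of all blocks of length $m/k$. We have shown that with probability at least $K^{-C}$, every copy of $I$ is crossed by a flat path. By independence, $I$ is crossed by one with probability at least $K^{-C/q}$. This tends to $1$ as $k\to\infty$.

\smallskip
\emph{Step 2: the contradiction.} Now apply Section 2.3 to $I$ itself, with $K=K_1$, $n=m/K_1$ and $w=K_1^{-0.4}W$. For each run and each grid state, recenter along the line through that state at the start of the run. The number of these lines does not depend on $k$. Step 1 and \eqref{noise} supply the states $z^-$ of Lemma \ref{grid}, and the failure of \eqref{seed} supplies the states $z^+$, both with $E=w+\max_i Y_i$. So outside an event whose probability tends to $0$ as $k\to\infty$,
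$$Y_I\le X:=CE\log K_1+CS\,1_{\{S>Z\}}.$$
We have $\|X\|_*\le Cw\log^2K_1\le W/10$ for large $K_1$. On the exceptional event $Y_I\le CS$, and $\EE e^{4CS/W}$ is bounded in terms of $K_1$. For large $k$, Cauchy--Schwarz now gives $\EE e^{2Y_I/W}\le2$.
\end{proof}

\medskip
\noindent
2.5. {\bf Improving the exponent.} We prove Theorem \ref{power} by induction on the scale. Choose a large power of four $j$, and then a much larger power of two $K$. Let $\chi=\frac12-1/\log_2K$, so that $K^\chi=\sqrt K/2$. Choose $A\ge K^{100}$ so large that $w_m\le Am^\chi$ for $m\le K^5$.

Now let $n\geq K^4$, assume $w_m\le Am^\chi$ for all $m<Kn$, and put $w=An^\chi$. We must show that
\begin{equation}\label{goal}
w_{Kn}\le\tfrac12\sqrt K\,w.
\end{equation}
Let $C_1$ be a large constant. If $w_m\le Am^\chi L^{-C_1}$ for some $m\in[n,K^{0.99}n]$, then \eqref{goal} follows from Proposition \ref{diffusive}(a) applied to blocks of length $m$. So we assume for the rest of this section that
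\begin{equation}\label{band}
Am^\chi L^{-C_1}\le w_m\le u_m\le Am^\chi\qquad\text{for }n\le m\le K^{0.99}n.
\end{equation}
Let $\mathcal R$ be the set of regular scales in $[K^{0.85}n,K^{0.9}n]$. We always have $u_{2m}\le Cu_m$, and $u_{2m}=2^{0.4}u_m$ unless $2m$ is regular. Hence \eqref{band} forces $|\mathcal R|\ge2c_1L$, where $c_1>0$ does not depend on $j$ or $K$.

Fix a block of length $Kn$, a run $J$ in it, and an index $k$ at least $K^{0.95}$ blocks from both ends of $J$. Put the origin of time at the end of block $k$, and let $B=K^{1.2}nw$. Our aim is to show that, given $\varphi_k$, the point $p^*$ is unlikely to lie in any prescribed interval of length $3B$. The first lemma says that moving to the left costs little in $\varphi_k$. The second says that it often saves more in $\beta_k$.

\begin{lemma}\label{past}
There is an event $\mathcal S_k$ of probability at least $1-K^{-2}$, determined by the $K^{0.95}$ blocks before time $0$, on which the following holds. Whenever $\|(p_0,\varphi_k(p_0))\|\le K^3w$, there are at least $c_1L$ scales $m\in\mathcal R$ such that
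$$\varphi_k(p_0)-\varphi_k(\hat p)\le j^{0.95}w_m+\frac{2(p_0-\hat p)}{j^{3/2}m}\qquad\text{for all }\hat p\le p_0.$$
\end{lemma}

\begin{lemma}\label{future}
Let $|p_0|\le K^3nw$, and let $\mathcal M\subseteq\mathcal R$ have at least $c_1L$ elements. With probability at least $1-e^{-\sqrt L}$, there are $m\in\mathcal M$ and $\hat p\le p_0$ such that
$$\beta_k(p)-\beta_k(\hat p)>j^{0.95}w_m+\frac{2(p_0-\hat p)}{j^{3/2}m}\qquad\text{whenever }|p-p_0|\le4B.$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{past}]
Let $\ell$ be the line through a grid state of norm at most $2K^3w$ at time $0$. Put $J_0=[-n,0]$ and $J_i=[-2^in,-2^{i-1}n]$ for $i\geq1$. Below, $a\ge1$ ranges over integers with $2^a\le K^{0.95}$. By Lemma \ref{concat}(b) and the definition of $u$,
$$\sum_a\frac{Y_{[-2^an,0]}(\ell)}{u_{2^an}}\le C\sum_iX_i,\qquad X_i=\sum_{a\ge i}2^{-0.4(a-i)}\,\frac{Y_{J_i}^{C4^{a-i}}(\ell)}{u_{2^in}}.$$
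The $X_i$ are independent, and $\|X_i\|_*\le C$ by Lemma \ref{cover}. So $\sum X_i\le CL$ with probability at least $1-K^{-10}$. Let $\mathcal S_k$ be the event that this holds for all such $\ell$. On $\mathcal S_k$, each $\ell$ has $Y_{[-M,0]}(\ell)\le Cu_M$ for all but $c_1L$ of the scales $M=2^an$, where $C$ does not depend on $j$.

Put $v_0=\varphi_k(p_0)$, let $\ell_0$ be the line through $(p_0,v_0)$, and take $\ell$ from the nearest grid state. For at least $c_1L$ scales $m\in\mathcal R$, the bound just proved holds at $M=j^{3/2}m$. Then $y:=Y_{[-M,0]}(\ell_0)\le Cu_M\le Cj^{0.9}w_m$ by \eqref{apriori}.

By (D1), the chord on $[-M,0]$ of a path to $(p_0,v_0)$ has slope at least $v_0-2y$. Put $D=p_0-\hat p$, and take the chord that ends at $\hat p$ and has slope $v_0-3y-D/M$. It starts strictly to the right of our path, and its defect is at most $Cy+D/M$. So (D3) and Lemma \ref{switch} give $\varphi_k(\hat p)\ge v_0-Cy-2D/M$. For large $j$ this is the stated inequality.
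\end{proof}

\begin{proof}[Proof of Lemma \ref{future}]
Let $\BB_x$ be the set of states at time $x$ that can reach a nonnegative slope at the end of $J$. For $m\in\mathcal M$ put
$$W=w_m,\quad s=jm,\quad M=j^{3/2}m,\quad y=j^{0.92}W,\quad g=c_0jW,\quad h=j^{1.1}W,\quad D=j^{2.2}mW.$$
For large $j$ we have $y+D/M\ll g$ and $sh\ll D$. By \eqref{band} we have $B\ll mW$. Let $t$ be the scale nearest to $mL^{-C_2}$, with $C_2$ so large that $w_t\le W/L^2$. Put $\tau=t+s$ and $\tau'=\tau+M$. We keep $cL/\log L$ scales of $\mathcal M$ for which the intervals $[t,\tau']$ are disjoint.

Let $\Omega$ be the event that all blocks after time $0$ have $Y_i\le L^2w$, and that $Y^{K^{10}}_{[0,t]}\le W$ for each scale kept. By Lemma \ref{cover}, $\PP(\Omega^c)\le K^{-100}$. For each scale we will define an event that depends only on the atoms after time $t$. Given the atoms after time $\tau'$, it will have probability at least $c_0^{\,j}/8$, and together with $\Omega$ it will imply the conclusion. Revealing the atoms from right to left then bounds the probability of failure by $K^{-100}+(1-c_0^{\,j}/8)^{cL/\log L}\le e^{-\sqrt L}$.

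\smallskip
\emph{Step 1: the best target.} For a state $z=(p,v)$ at time $\tau'$, let $o(z)=p-\tau'v-p_0$. Among the states of $\BB_{\tau'}$ with $o(z)\le0$, let $z^*$ minimize the \emph{cost} $v+5|o(z)|/M$, and let $b$ be the minimum. On $\Omega$, \eqref{conf} shows that a minimizer exists and that its slope, $b$ and $o(z^*)/M$ are all $O(Z)$. If this fails, we declare the event to occur.

From now on subtract the line $p_0+bx$ from all positions and $b$ from all slopes, so that $p_0=b=0$. The line through $z^*$ is then $\ell^*(x)=o^*+v^*x$, with $o^*\le0$ and $v^*=-5|o^*|/M$. In the original coordinates, all the lines used below have norm at most $W^2$, so Lemma \ref{cover} applies to them.

\smallskip
\emph{Step 2: the block $[\tau,\tau']$.} We require $Y_{[\tau,\tau']}(\ell)\le y$ for $\ell=0$ and $\ell=\ell^*$. By \eqref{apriori} this has conditional probability at least $\frac12$. It implies that
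\begin{align}
&(p,v^*+g/4)\in\BB_\tau&&\text{whenever }|p-\ell^*(\tau)|\le3D,\label{easy}\\
&v\ge-C(y+|p|/M)&&\text{for all }(p,v)\in\BB_\tau.\label{hard}
\end{align}
Here \eqref{easy} is (D3) for the chord from $p$ to the position of $z^*$. For \eqref{hard}, suppose $(p,v)\to(p',v')\in\BB_{\tau'}$ with chord $\gamma$. Its defect is $e\le y+(|p|/M+2|\gamma'|)/100$. Put
$$v''=\big\lceil\max(\gamma'+e,\ p'/\tau')\big\rceil,\qquad r=e+|p|/M+|\gamma'|/100+1.$$
Then $(p',v'')\in\BB_{\tau'}$ by (D1), and $o(p',v'')\le0$. Both $v''$ and $p'/\tau'$ are within $r$ of $\gamma'$, so this state has cost at most $\gamma'+12r$. The cost is nonnegative, and $12r\le C(y+|p|/M)+|\gamma'|/2$. Hence $\gamma'\ge-C(y+|p|/M)$, and (D1) gives \eqref{hard}.

\smallskip
\emph{Step 3: the block $[t,\tau]$.} Let $\hat z=(\ell^*(t)-2D,\ v^*-3g/4)$. We require:
\begin{itemize}
\item[(a)] $T_{[t,\tau]}(\hat z)\ge g$;
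\item[(b)] $T_{[t,\tau]}(p,-g/3)<g/8$ for all $|p|\le mW$;
\item[(c)] $Y_{[t,\tau]}(\ell)\le h$ for $\ell=0$ and for the line through $\hat z$, and the reference curve $\Gamma$ of $(-D,0)$ stays within $D/2$ of $-D$.
\end{itemize}
Event (a) has probability at least $c_0^{\,j}$ by Proposition \ref{burst}. Event (b) has probability at least $\frac12$ by (D1) and \eqref{apriori}, applied around the line through $(0,-g/3)$. Event (c) fails with probability at most $j^{Cj}e^{-cj^{1.1}}\ll c_0^{\,j}$, by \eqref{noise} and the argument for \eqref{tails} with $j$ blocks of length $m$.

On (c), a path with positive gain from one of the states in (a) or (b) stays within $Csh$ of the line through that state, by (D1) and (D2). So the paths relevant to (a) stay to the left of $\Gamma$, and those relevant to (b) stay to its right. After recentering at $\Gamma$, paths on the left are determined by the atoms of negative index, and paths on the right by the others. Thus on (c), the events (a) and (b) coincide with two independent events. All three therefore occur with probability at least $c_0^{\,j}/4$.

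\smallskip
\emph{Step 4: the conclusion.} Assume $\Omega$ and the events of Steps 2 and 3. By (a) and \eqref{easy}, $\hat z\in\BB_t$. Take the chord on $[0,t]$ with slope $v^*-2g/3$ that ends at the position of $\hat z$. It starts at some $\hat p\in[o^*-2D,o^*-D]$ and has defect at most $2W$. So (D3) gives
$$\beta_k(\hat p)\le v^*-0.6g.$$

We claim that $\beta_k(p)>-g/2$ for $|p|\le4B$. Otherwise a path from $(p,-g/2)$ passes through some $(p_1,v_1)$ at time $t$ and some $(p_2,v_2)\in\BB_\tau$. Let $R$ be the larger absolute value of its two chord slopes. Their defects are at most $2W+K^{-9}R$ and $2h+3R/100$, and \eqref{hard} gives $v_2\ge-Cy-Cj^{-1/2}R$. The bound on the rise now gives $R\le Ch+R/2$, so $R\le Ch$. It follows that $|p_1|\le mW$, $v_1\le-g/3$ and $v_2\ge-g/5$. This contradicts (b).

Hence $\beta_k(p)-\beta_k(\hat p)\ge g/10+5|o^*|/M$. For large $j$ this exceeds $j^{0.95}W+2(|o^*|+2D)/M$, as required.
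\end{proof}

With both lemmas in hand, we can finish the induction.

\begin{proof}[Proof of Theorem \ref{power}]
Condition on $\FF_{k-1}$. Suppose that the earlier blocks have $Y_i\le K^{0.1}w$ and that $\PP(\mathcal S_k^c\mid\FF_{k-1})\le1/K$. We claim that
\begin{equation}\label{smallvar}
s_k^2\le CL^4e^{-\sqrt L}w^2.
\end{equation}

Regard each atom $\xi_x(i)$ as the parent of the atoms $\xi_{x+1}(i')$ with $\Lambda_x(i)\le i'<\Lambda_x(i+1)$. The atoms of block $k$ then form an i.i.d.\ sequence of marked Galton--Watson trees, indexed by position at the start of the block. Cut this sequence at the points $aB$, $|a|\le K$, into $2K+2$ independent \emph{cells}. The boundaries between cells are the reference curves of the states $(aB,0)$. Let $\varphi^a$ be the profile obtained by resampling cell $a$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} gives
$$s_k^2\le\sum_a\EE\big[\big(F_k(\varphi_k)-F_k(\varphi^a)\big)_+^2\bigm|\FF_{k-1}\big].$$

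Since $|F_k|\le Z$, we may discard events of probability $K^{-50}$. By \eqref{noise}, we may assume that in both realizations every boundary stays within $D_0=nw/K^6$ of its starting point. By Lemma \ref{cover}, we may assume that $Y_i\le L^2w$ for both realizations of block $k$ and for all later blocks. By the induction hypothesis at scale $n/K^4$, we may also assume that $Y^{K^{10}}_{[0,n/K^4]}\le w/K^{1.5}$. Only the case where the maximum in \eqref{pair} is at least $-Z$ matters. Then \eqref{loc} holds with $S\le CZ$. By (D2), during block $k$ the path to $p^*$ stays within $CnZ\ll B$ of $p^*$.

Suppose first that $p^*$ is further than $B$ from the roots of cell $a$. Then the path stays on one side of this cell. Resampling the cell only translates the atoms on that side, by at most $2D_0$ at each time. The translated path still satisfies \eqref{step}, with the same slopes and the same start. So $\varphi^a(q)\ge\varphi_k(p^*)$ for some $q$ with $|q-p^*|\le2D_0$. Lemma \ref{overtake} on $[0,n/K^4]$ gives $\beta_k(q-2D_0)\le\beta_k(p^*)+w/K$.

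If instead $p^*$ is within $B$ of those roots, we use \eqref{replace} and Lemma \ref{overtake} on $[0,n]$, and lose at most $CL^2w$. Since $\beta_k(\cdot-2D_0)$ has the law of $\beta_k$, the two cases give
$$F_k(\varphi_k)-F_k(\varphi^a)\le CL^2w\,P_a+2w/K,$$
where $P_a$ is the probability of the second case given $\varphi_k$.

We have $\sum_aP_a\le4$, and $P_a=0$ for the two unbounded cells by \eqref{loc}. If $P_a>0$, let $p_0$ maximize $\varphi_k$ on the interval of length $3B$ in question. Then $\|(p_0,\varphi_k(p_0))\|\le K^3w$. On $\mathcal S_k$, apply Lemma \ref{future} to the scales supplied by Lemma \ref{past}. With probability at least $1-e^{-\sqrt L}$, the value of $\varphi_k-\beta_k$ at some $\hat p$ exceeds its value at every point of the interval. So $P_a\le e^{-\sqrt L}$ on $\mathcal S_k$, and \eqref{smallvar} follows.

The event $\PP(\mathcal S_k^c\mid\FF_{k-1})>1/K$ has probability at most $1/K$. These events are independent as $k$ runs through a residue class modulo $\lceil K^{0.95}\rceil$. So outside an event of probability at most $\exp(-K^{0.02})$, each class contains at most $K^{0.04}$ such $k$, and all $Y_i$ are at most $K^{0.1}w$. Then \eqref{smallvar} holds for all but $3K^{0.99}$ indices, and $s_k\le CLw$ for the rest.

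Proposition \ref{diffusive}(b) therefore applies with $G=e^{\sqrt L/4}$. It gives $w_{Kn}\le L^Ce^{-\sqrt L/8}\sqrt K\,w$, which implies \eqref{goal} for large $K$.
\end{proof}

\medskip
\noindent
2.6. {\bf Deducing Theorem \ref{main}.} We may assume that $N$ is large. Levine and Liang showed that stabilizing any configuration with at least one active particle on every site yields a sample of $\pi_N$ \cite[Theorem 1 and its proof]{LL}. We start with $\eta(x)=N^3$ active particles on each site. We use the standard construction in which every site has an independent stack of left, right and sleep instructions \cite{Rolla}.

Let $l_x(k)$ and $r_x(k)$ count the left and right jumps among the first $k$ jump instructions at $x$, with $r_0=l_{N+1}=0$. Let $\sigma_x[k]$ indicate that there is a sleep instruction between jumps $k$ and $k+1$. For $j\ge0$, let $g_x(j)$ be the number of right jumps between the $j$th and $(j+1)$th left jumps, and put $\sigma_x(j,i)=\sigma_x[j+\Lambda_x(j)+i]$. These are atoms as in Section 2.1, and we sample all other atoms independently.

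Let $U_x$ be the number of jumps made from $x$. Then $U$ is the least nonnegative solution of
\begin{equation}\label{lap}
\eta(x)+r_{x-1}(U_{x-1})+l_{x+1}(U_{x+1})-U_x\le\sigma_x[U_x],\qquad1\le x\le N.
\end{equation}
This is the usual least action principle. For $U$ itself the left side is $\zeta(x)$, and a particle that remains has used a sleep instruction. If $U'$ is another solution, consider the first time that some site $x$ makes jump number $U'_x+1$. By \eqref{lap}, $\sigma_x[U'_x]=1$, and $x$ has held at most one particle since its previous jump. That particle has fallen asleep and has not been woken, so it cannot jump.

The states $z_x=(p_x,v_x)$ with $p_x=l_{x+1}(U_{x+1})$ and $v_x=p_x-r_x(U_x)$ form a path on $[0,N]$, which we call the \emph{true path}. It satisfies $v_x-v_{x-1}=\zeta(x)-\eta(x)$.

The true path is lowest in the following sense. Suppose a path on $[a,b]$ starts at $z_a$, ends at position $p_b$, and has nonnegative positions $\tilde p_x$. Then $\tilde p_x\ge p_x$ throughout. Indeed, by \eqref{step}, replacing $U_x$ with $\min(U_x,\tilde p_{x-1}+\tilde R_x)$ on $(a,b]$ gives another solution of \eqref{lap}.

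Let $\Omega_N$ be the event that $\sum U_x\le N^9$ and that $p_x\ge N^3/3$ for all $x<N$. Each particle makes at most $N^2$ jumps on average, and $U_x\ge N^3-1$. So $\PP(\Omega_N^c)\le2N^{-3}$.

\begin{lemma}\label{window}
Let $m$ be a scale and $0\le a\le N-2m$. For each state $z$ there is a variable $X_{a,m}(z)$, determined by the atoms at times in $(a,a+2m]$, with $\|X_{a,m}(z)\|_*\le Cm^\chi$. On $\Omega_N$ we have $|\zeta(a,a+m]-\rho m|\le CX_{a,m}(z_a)$.
\end{lemma}

\begin{proof}
Recenter at $z$ with a balanced $\tilde\eta$, and move time $a$ to $0$. For scales $r\le m$, put $y_r=Y_{[0,r]}+Y_{[r,2r]}$, and let $X=\sum_r(m/r)^{1/4}y_r$. Theorem \ref{power} gives the bound on $\|X\|_*$.

Now take $z=z_a$, so that the true path starts at $(0,0)$. We may assume $X\le m$. Let $\alpha_r=(-p_r/r)_+$, and note that $\alpha_1\le1$. Fix $r\leq m$, and put $\alpha=\alpha_{2r}$ and $E=4y_r+\alpha/25$.

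Suppose $\alpha\ge2E$. The chords on $[0,r]$ and $[r,2r]$ with slopes $-\alpha+E$ and $-\alpha-E$ join $0$ to $p_{2r}$, and their defects are at most $E-2$. By (D3), some path from $(0,0)$ has these chords. By (D1) and (D2) it stays within $Cm^2$ of the true path, so on $\Omega_N$ its original positions are nonnegative. Since the true path is lowest, $\alpha_r\ge\alpha-E$.

In all cases, then, $\alpha\le\alpha_r+2E$, which gives $\alpha_{2r}\le1.1\alpha_r+9y_r$. As $1.1<2^{1/4}$, we get $\alpha_m,\alpha_{2m}\le CX$. By (D1) on $[0,m]$, both $p_m/m$ and $v_m$ are at most $CX$. So the true chord on $[m,2m]$ has slope at least $-CX$, and (D1) gives $v_m\ge-CX$. Finally, $v_m$ is within $1$ of $\zeta(a,a+m]-\rho m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Cover $(0,N-1]$ from left to right by $O(\log N)$ windows, each time taking the largest scale allowed by Lemma \ref{window}. On $\Omega_N$, each $z_a$ lies in a fixed set of at most $N^C$ states. By a union bound, $|\zeta(0,N]-\rho N|\le CN^\chi\log^2N$ with probability at least $1-CN^{-3}$. This proves (i) with $\rho$ in place of $\rho_c$, for any $\epsilon<1-2\chi$. Since $\EE\zeta(0,N]/N\to\rho_c$ by \cite{HJJ2}, we have $\rho=\rho_c$.

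(ii) Fix a scale $m$ and $y>0$. Let $\delta=2e^{-cy/m^\chi}$, which bounds $\PP(X_{a,m}(z)>y)$. Call $a$ \emph{bad} if $X_{a,m}(z_a)>y$. If there are $2mk$ bad sites, then there are bad sites $a_1<\dots<a_k$ whose gaps $d_i=a_{i+1}-a_i$ are all at least $2m$, where $a_{k+1}=N$. We count the possible sequences of states at these sites.

Recenter at a candidate $z$ for $z_{a_i}$, with a balanced $\tilde\eta$. For the next $d_i$ steps, the true slope lies in $[-d_i,d_i]$. Since $p_x=R_x+v_x$, the true position lies between the reference curves of $(0,-d_i)$ and $(1,d_i+1)$. By \eqref{noise}, the number of resulting candidates for $z_{a_{i+1}}$ has $L^2$ norm at most $Cd_i^3$. So its expectation on the event $X_{a_i,m}(z)>y$ is at most $C\delta^{1/2}d_i^3$.

Different gaps use independent atoms, and $\prod d_i\le(N/k)^k$. Hence the probability that $\Omega_N$ holds and there are $2mk$ bad sites is at most
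$$N^C\binom Nk\Big(C\delta^{1/2}(N/k)^3\Big)^k\le N^C\Big(C\delta^{1/2}(N/k)^4\Big)^k.$$
This tends to $0$ if $k=\lceil C'\delta^{1/8}N\rceil$ with $C'$ large. Therefore
$$\limsup_{N\to\infty}\frac1N\sum_a\PP\big(|\zeta(a,a+m]-\rho m|>Cy\big)\le\min\big(1,\ Cm\,e^{-cy/m^\chi}\big).$$
The deviations are at most $m$, so we may integrate over $y$. This bounds the left side of (ii) by $Cm^{2\chi}\log^2(2m)$ when $m$ is a scale. For general $m$, split the window according to the binary expansion of $m$ and use Minkowski's inequality. This proves (ii) for any $\epsilon<1-2\chi$.
\end{proof}

\end{document}
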